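\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title[Maximal estimates and finite type]{On the finite type of pseudoconvex domains\\ with maximal estimates in $\C^n$, $n\geq3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if the $\dbar$-Neumann problem of a smooth bounded pseudoconvex domain in $\C^n$ satisfies maximal estimates on $(0,q)$-forms, $1\le q\leq n-2$, then it is subelliptic on such forms, with a sharp bound for the type in terms of the pinching of the Levi form. The corresponding condition on the Levi form excludes $q$-dimensional varieties even from a boundary of class $C^2$.
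\end{abstract}

\maketitle

\section{Introduction and main results}

Can a smooth bounded pseudoconvex domain $\Omega\subseteq\C^n$, $n\geq 3$, satisfy maximal estimates and still have a boundary point of infinite type, or a complex variety in its boundary? We prove that it cannot. General background on the $\dbar$-Neumann problem may be found in \cite{Str}.

Put $m=n-1$ and let $\rho$ be a defining function. Near a boundary point choose a frame $L_1,\dots,L_n$ of $(1,0)$ vector fields with $L_j\rho=0$ for $j\leq m$. \emph{Maximal estimates} hold on $(0,q)$-forms if every boundary point has a neighborhood $U$ such that
\begin{equation}\label{max}
\sum_{j=1}^{m}\|L_ju\|^2+\sum_{j=1}^n\|\overline L_ju\|^2\lesssim Q(u):=\|\dbar u\|^2+\|\dbar^*u\|^2+\|u\|^2
\end{equation}
for all $(0,q)$-forms $u\in \mathrm{Dom}(\dbar^*)$ that are smooth on $\overline\Omega$ and supported in $U$. A \emph{subelliptic estimate} of order $\eps$ is the inequality $\|u\|_\eps^2\lesssim Q(u)$ for the same forms. We write $\lambda_1\leq\dots\leq\lambda_m$ for the eigenvalues of the Levi form.

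The previous work closest to our question is the following.

\begin{itemize}
\item[(a)] Derridj \cite{Der} for $q=1$, and Ben Moussa \cite{BM} in general, proved that maximal estimates on $(0,q)$-forms are equivalent to the existence of $c>0$ with
\begin{equation}\label{Dq}
\lambda_1+\dots+\lambda_q\geq c\,(\lambda_1+\dots+\lambda_m)\quad\text{on }b\Omega.\tag{$D_q$}
\end{equation}
For $q=1$ this says that the eigenvalues are comparable. For $q=n-1$ it is no restriction.

\item[(b)] When finite type is assumed in addition, there is a precise regularity theory. See for instance Koenig's Sobolev and H\"older estimates \cite{Koe}.

\item[(c)] \c{C}elik, \c{S}ahuto\u{g}lu and Straube \cite{CSS} showed that on a \emph{convex} domain maximal estimates exclude varieties from the boundary, except for those of dimension $n-1$ and their subvarieties. For pseudoconvex domains with comparable eigenvalues they showed that compactness, or subellipticity, holds in one degree $1\le q\le n-1$ if and only if it holds in all of them.

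\item[(d)] Liu and Straube \cite{LS} proved Sobolev regularity of the $\dbar$-Neumann operator $N_q$ under \eqref{Dq}, provided that the Diederich--Forn\ae ss index is one.

\item[(e)] On convex domains, varieties in the boundary are detected by the failure of compactness \cite{FS}. Without convexity this was proved under nondegeneracy assumptions transverse to the variety, by \c{S}ahuto\u{g}lu and Straube \cite{SS} and by Dall'Ara \cite{Dal}. It is false in general, by a recent example of Wang, Yuan and Zhang \cite{WYZ}.
\end{itemize}

These results leave open whether convexity is needed in (c), whether the exceptional varieties in (c) exist when $n\geq3$, and whether the extra hypotheses in (b) and (d) can ever fail to be redundant. We settle all three points.

For $P\in b\Omega$, let $\tau(P)$ be the supremum of the orders of contact at $P$ of nonsingular complex hypersurfaces with $b\Omega$. Let the \emph{pinching constant} $\kappa(P)\in[1,\infty]$ be the infimum of the numbers $\kappa\geq1$ such that
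\begin{equation}\label{pinch}
\lambda_m\leq\kappa\,\frac{\lambda_1+\dots+\lambda_{m-1}}{m-1}
\end{equation}
in some neighborhood of $P$ in $b\Omega$. If \eqref{Dq} holds with $q\leq n-2$, then $\kappa(P)\leq (m-1)/c$ at every point.

\begin{thm}\label{main}
Let $\Omega\subseteq\C^n$ be a smooth bounded pseudoconvex domain with maximal estimates on $(0,q)$-forms, where $1\leq q\leq n-2$. Then for every $P\in b\Omega$:
\begin{enumerate}
\item[(i)] $\tau(P)\leq2\kappa(P)<\infty$;
\item[(ii)] a subelliptic estimate of order $\eps>0$ holds on $(0,q)$-forms near $P$ if and only if $\eps\leq1/\tau(P)$;
\item[(iii)] no $q$-dimensional variety has order of contact greater than $\tau(P)$ with $b\Omega$ at $P$.
\end{enumerate}
In particular, $N_q$ is compact and is bounded on every Sobolev space $W^s$, $s\geq0$. If $q=1$, then $\Omega$ is of finite D'Angelo type.
\end{thm}

The exclusion of varieties requires only enough smoothness to define the Levi form.

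\begin{thm}\label{rough}
Let $M\subseteq\C^n$ be a pseudoconvex hypersurface of class $C^2$ satisfying \eqref{Dq}, where $1\leq q\leq n-2$.
\begin{enumerate}
\item[(i)] Every $q$-dimensional complex manifold in $M$ is locally contained in a complex hypersurface lying in $M$.
\item[(ii)] If $M$ is the boundary of a bounded domain, then it contains no complex variety of dimension $q$ or more.
\end{enumerate}
\end{thm}

Some remarks on the hypotheses and the constants are in order.

\begin{itemize}
\item[(a)] The restriction $q\leq n-2$ is necessary. Every smooth bounded pseudoconvex domain in $\C^2$ has maximal estimates, including the worm domains, on which global regularity fails \cite{Chr}.

\item[(b)] The bound in Theorem \ref{main}(i) is attained for every even type. On $\{(z,w)\in\C^m\times\C\colon |z|^{2k}+|w|^2<1\}$ the eigenvalues near $P=(0,1)$ are $k|z|^{2k-2}(1,\dots,1,k+o(1))$. Hence $\kappa(P)=k$, while $\tau(P)=2k$.

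\item[(c)] Finite type is a global consequence of \eqref{Dq}, not a local one. Near the origin, the Levi form of $\{\Re w=|w|^2|z|^2\}$ is $(1+o(1))|w|^2$ times the Euclidean metric, and this hypersurface contains $\{w=0\}$. Lemma \ref{type} shows that complex hypersurfaces are the only local obstruction.

\item[(d)] For $q\leq n-2$ the assumption on the index in \cite{LS} can be dropped. For bounded domains with comparable eigenvalues and $n\ge3$, the finite type assumption in \cite{Koe} holds automatically.
\end{itemize}

\subsection{Structure of the paper}
Our argument is related to the method of \cite{Dal}, which refines a lemma of Bedford and Forn\ae ss \cite{BF}. There the domain is viewed as a family of slices transverse to a complex manifold in the boundary. All slices are put in normal form simultaneously, one order at a time, and an anisotropic scaling turns pseudoconvexity into a constraint on the first term that cannot be removed. In \cite{Dal} a hypothesis guarantees that this procedure terminates.

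We must deal with the case in which it does not. In Section \ref{structure-sec} we normalize the slices to all orders at once. The price is that the complex hypersurfaces of high contact are replaced by a real submanifold $S$, ruled by complex tangential curves. Positivity of the Levi form then shows that $S$ is complex after all. Along a manifold of dimension $q$ this follows from a domain of dependence argument, as for symmetric hyperbolic systems. At a single point it follows from the doubling inequality of Section \ref{doubling-sec}, which is the main new ingredient. The ruling is a version of the radial gauge of gauge theory, and the passage from doubling to unique continuation is familiar from \cite{GL}.

Section \ref{scaling-sec} runs the standard normalization and scaling, of which \cite{Dal} gives a parametric version, to obtain the sharp bound for the type. Section \ref{sub-sec} collects what we need about subelliptic estimates, and Section \ref{proof-sec} proves the theorems. Two computations are left to the appendices.

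\section{Local structure of a pseudoconvex boundary along a complex submanifold}\label{structure-sec}

In this section and the next, $M$ is a pseudoconvex hypersurface of class $C^2$ and $H$ is its complex tangent bundle. Differential forms are real. We write $e_1,\dots,e_m$ for the standard basis of $\C^m$, and $\tr\eta=\sum_j\eta(e_j,ie_j)$ for a $2$-form $\eta$. This trace is the same in every unitary basis.

A \emph{graph chart} centered at $P\in M$ is a system of holomorphic coordinates $(z,w)\in\C^m\times\C$, vanishing at $P$, in which the pseudoconvex side of $M$ is $\{\Re w>\varphi(z,\Im w)\}$ for a $C^2$ function $\varphi$. We use $z$ and $t=\Im w$ as coordinates on $M$. Define forms in the variable $z$, with coefficients depending on $(z,t)$, by
\begin{equation}\label{forms}
a=\frac{d^c_z\varphi-\varphi_t\,d_z\varphi}{1+\varphi_t^2},\qquad\beta=\partial_ta,\qquad\omega=d_za+a\wedge\beta,
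\end{equation}
where $d^c=i(\dbar-\partial)$. The form $a$ is of class $C^1$. By Proposition \ref{levi}, $H=\ker(a-dt)$, and $\omega$ is a nonnegative $(1,1)$-form representing the Levi form. In particular $|\omega|\lesssim\tr\omega$.

Let $V\subseteq M$ be a complex manifold through $P$ of dimension $d$, $0\leq d\leq m-1$. Since $T_PV\subseteq H_P$, there is a graph chart in which
\[
V=\{z''=0,\ w=0\},\qquad z=(z',z'')\in\C^d\times\C^{m-d}.
\]
We call such a chart \emph{adapted} to $V$. If $d=0$, then $z=z''$ and every graph chart centered at $P$ is adapted.

\begin{lem}\label{structure}
In a chart adapted to $V$ there are a ball $B=\{|z|<r_0\}$ and a $C^1$ function $\psi:B\to\R$ with the following properties. Let $S\subseteq M$ be the graph $\{t=\psi(z)\}$, and put
\[
\sigma_z=a_{(z,\psi(z))}-d\psi_z,\qquad\eta_z=\omega_{(z,\psi(z))},\qquad\Lambda=\tr\eta.
\]
\begin{enumerate}
\item[(i)] $\psi(z',0)=0$, and the curves $s\mapsto(z',sz'',\psi(z',sz''))$ are tangent to $H$.
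\item[(ii)] For $z\in B$ and $v=(v',v'')\in\C^m$,
\[
|\sigma_z(v)|\leq C|z''|\int_0^1(|v'|+s|v''|)\,\Lambda(z',sz'')\,ds.
\]
\item[(iii)] The form $\sigma+d\psi$ is of class $C^1$, so $d\sigma$ is continuous, and $|d\sigma-\eta|\leq C|\sigma|$.
\item[(iv)] If $\sigma$ vanishes on an open set, the part of $S$ above it is a complex hypersurface.
\end{enumerate}
The constants $r_0$ and $C$ depend only on the size of the chart and the $C^2$ norm of $\varphi$.
\end{lem}

\begin{proof}
Put $Y=(0,z'')$. For small $z$, the problem
\begin{equation}\label{ode}
\partial_st=a_{(z',sz'',t)}(Y),\qquad t(0,z)=0
\end{equation}
has a solution $t(s,z)$ for $0\leq s\leq1$, of class $C^1$. Define $\psi(z)=t(1,z)$. By uniqueness $t(s,z)=\psi(z',sz'')$, which gives (i).

To prove (ii), fix $z$ and $v$, and evaluate all forms along the curve in (i). Let $v_s=(v',sv'')$, let $u(s)$ be the derivative of $t(s,\cdot)$ at $z$ in the direction $v$, and set
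\[
g(s)=a(v_s)-u(s)=\sigma_{(z',sz'')}(v_s).
\]
We have $g(0)=0$ because $V$ is tangent to $H$. Write $D$ for directional derivatives in $z$. The variational equation of \eqref{ode} and the chain rule give
\begin{align*}
u'&=(D_{v_s}a)(Y)+u\,\beta(Y)+a(0,v''),\\
(a(v_s))'&=(D_Ya)(v_s)+a(Y)\beta(v_s)+a(0,v'').
\end{align*}
Subtracting and substituting $u=a(v_s)-g$, we find
\[
g'=\omega(Y,v_s)+\beta(Y)\,g.
\]
Since $\beta$ is bounded and $|\omega|\lesssim\tr\omega$, Gronwall's inequality gives the required bound for $g(1)=\sigma_z(v)$.

The form $\sigma+d\psi=a_{(z,\psi(z))}$ is a composition of $C^1$ maps. Its exterior derivative is
\[
d_za+d\psi\wedge\beta=d_za+(a-\sigma)\wedge\beta=\eta-\sigma\wedge\beta,
\]
which proves (iii).

Where $\sigma=0$, the tangent space of $S$ is $H$. There $S$ is the graph of the $C^1$ function $w=\varphi(z,\psi(z))+i\psi(z)$, whose differential is complex linear. This proves (iv).
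\end{proof}

The next lemma says that under \eqref{Dq} a complex manifold of dimension $q$ can be slid inside $M$ in every direction of the transverse slices.

\begin{lem}\label{slide}
Suppose that $d=q\geq1$ and that \eqref{Dq} holds near $P$. Then $\sigma=0$ near the origin.
\end{lem}

\begin{proof}
By Proposition \ref{levi}(ii) and Lemma \ref{structure}(iii), after shrinking $B$ we have
\begin{equation}\label{partial}
\Lambda\lesssim\sum_{j=1}^q\eta(e_j,ie_j)\leq\sum_{j=1}^qd\sigma(e_j,ie_j)+C|\sigma|.
\end{equation}
Fix a unit vector $e\in\C^{m-q}$ and put $F(z',s)=\int_0^s\Lambda(z',s'e)\,ds'$. Lemma \ref{structure}(ii) gives $|\sigma_{(z',se)}|\lesssim F(z',s)$.

The last sum in \eqref{partial} involves only derivatives in $z'$. Multiply \eqref{partial} by a compactly supported Lipschitz function $\chi(z')\geq0$, and integrate by parts on the slice $z''=se$. We obtain
\begin{equation}\label{energy}
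\int\chi\,\partial_sF\,dz'\leq C_1\int(|\nabla\chi|+\chi)F\,dz',
\end{equation}
with $C_1\geq1$ independent of $\chi$, $s$ and $e$.

Let $r=r_0/2$. For $0\leq s<r/C_1$ put
\[
\chi_s(z')=\max\{r-C_1s-|z'|,0\},\qquad E(s)=\int\chi_s(z')F(z',s)\,dz'.
\]
Since $\partial_s\chi_s=-C_1|\nabla\chi_s|$ almost everywhere, \eqref{energy} yields $E'\leq C_1E$. As $E\geq0$ and $E(0)=0$, it follows that $E\equiv0$. So $F$ vanishes where $|z'|+C_1s<r$. Since $e$ was arbitrary, $\sigma=0$ on $\{|z'|+C_1|z''|<r\}$.
\end{proof}

\section{A doubling lemma}\label{doubling-sec}

We now take $V=\{P\}$ in Lemma \ref{structure}. Let $A(r)$ be the mean of $\Lambda$ over the sphere $\{|z|=r\}$, and put
\[
I(r)=\int_0^rsA(s)\,ds.
\]
If $\kappa(P)<\infty$, then by Proposition \ref{levi}(iii) there is $\kappa$ such that, on a sufficiently small chart,
\begin{equation}\label{frame}
\omega(f_1,if_1)\leq\frac{\kappa}{m-1}\sum_{j=2}^m\omega(f_j,if_j)\quad\text{for every unitary basis }f_1,\dots,f_m.
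\end{equation}

\begin{lem}\label{doubling}
Assume \eqref{frame}. There is $K>0$, depending only on $m$, $\kappa$ and the constants of Lemma \ref{structure}, such that
\[
I(r)\leq(r/s)^KI(s)\qquad(0<s\leq r<r_0).
\]
Consequently, if $\Lambda(z)=O(|z|^N)$ for every $N$, then $\Lambda\equiv0$ on $B$ and $S$ is a complex hypersurface.
\end{lem}

\begin{proof}
We use the radial and tangential means $\langle\,\cdot\,\rangle_1$ and $\langle\,\cdot\,\rangle_2$ of a $2$-form, defined in Appendix \ref{average-app}. Both $\langle\eta\rangle_1$ and $\langle\eta\rangle_2$ are nonnegative, and $A=\langle\eta\rangle_1+(m-1)\langle\eta\rangle_2$. Averaging \eqref{frame} gives $\langle\eta\rangle_1\leq\kappa\langle\eta\rangle_2$. Therefore
\begin{equation}\label{tangential}
A\leq(\kappa+m-1)\langle\eta\rangle_2.
\end{equation}

By Lemma \ref{structure}(ii), the mean of $|\sigma|$ over $\{|z|=r\}$ is at most
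\[
Cr\int_0^1sA(sr)\,ds=C\,\frac{I(r)}r.
\]
Lemma \ref{structure}(iii) then gives
\[
|\langle d\sigma\rangle_j(r)-\langle\eta\rangle_j(r)|\leq C'\,\frac{I(r)}r\qquad(j=1,2).
\]
Apply Proposition \ref{average} to the $C^1$ form $\sigma+d\psi$. Since $\langle\eta\rangle_1\leq A$ and $I$ is nondecreasing,
\begin{align*}
\langle\eta\rangle_2(r)&\leq\frac2{r^2}\int_0^rs\,\langle d\sigma\rangle_1(s)\,ds+C'\frac{I(r)}r\\
&\leq\frac2{r^2}\int_0^r\bigl(sA(s)+C'I(s)\bigr)\,ds+C'\frac{I(r)}r
\ \leq\ (2+3C'r_0)\frac{I(r)}{r^2}.
\end{align*}
Together with \eqref{tangential}, this shows that $rI'(r)=r^2A(r)\leq KI(r)$ for a suitable $K$. Thus $r^{-K}I(r)$ is nonincreasing, which is the stated inequality.

If $\Lambda(z)=O(|z|^N)$ for every $N$, then $s^{-K}I(s)\to0$ as $s\to0$, so $I\equiv0$. Since $\Lambda$ is continuous and nonnegative, it vanishes on $B$. Parts (ii) and (iv) of Lemma \ref{structure} finish the proof.
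\end{proof}

It follows that a complex hypersurface in $M$ has no edge, and this is incompatible with compactness of $M$.

\begin{prop}\label{noleaf}
Let $\Omega\subseteq\C^n$, $n\geq3$, be a bounded pseudoconvex domain with $C^2$ boundary, such that $\kappa(P)<\infty$ for every $P\in b\Omega$. Then $b\Omega$ contains no germ of a complex hypersurface.
\end{prop}

\begin{proof}
Let $Z$ be the set of points of $b\Omega$ lying on a germ of a nonsingular complex hypersurface contained in $b\Omega$. We first show that $Z$ is closed.

Let $P\in\overline Z$, and fix a graph chart centered at $P$ on which \eqref{frame} holds. For $P'\in b\Omega$ near $P$, a translation of the coordinates gives a graph chart centered at $P'$. Lemmas \ref{structure} and \ref{doubling} apply in these charts with $r_0$ and $K$ independent of $P'$. We mark the resulting objects with the subscript $P'$.

Suppose that $P'\in Z$. The complex hypersurface through $P'$ has tangent space $H$ at each of its points. It is therefore a graph $t=\widetilde\psi(z)$ with $d\widetilde\psi=a$. By uniqueness in \eqref{ode}, $\psi_{P'}=\widetilde\psi$ near $0$. Hence $\sigma_{P'}=0$ near $0$, and so $\Lambda_{P'}=0$ near $0$ by Lemma \ref{structure}(iii). By Lemma \ref{doubling}, $\Lambda_{P'}$ vanishes on the whole ball $\{|z|<r_0\}$.

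Now let $P'\to P$ within $Z$. Solutions of \eqref{ode} depend continuously on the initial point, so $\Lambda_{P'}\to\Lambda_P$ pointwise. Thus $\Lambda_P\equiv0$, and $S_P$ is a complex hypersurface through $P$. This proves that $Z$ is closed.

If the compact set $Z$ were nonempty, the squared Euclidean norm would attain its maximum over $Z$ at some point. The complex hypersurface through that point lies in $Z$, and the squared norm is strictly plurisubharmonic on it. This contradicts the maximum principle, so $Z=\emptyset$. A singular germ has regular points, and is excluded as well.
\end{proof}

\section{Normal forms and anisotropic scaling}\label{scaling-sec}

From now on $M$ is smooth. The following dichotomy is the local form of Theorem \ref{main}(i).

\begin{lem}\label{type}
Let $M\subseteq\C^n$, $n\geq3$, be a smooth pseudoconvex hypersurface, and suppose that $\kappa(P)<\infty$. Then either $\tau(P)\leq2\kappa(P)$, or $M$ contains a complex hypersurface through $P$.
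\end{lem}

\begin{proof}
A translation and a unitary map give a graph chart centered at $P$ with $d\varphi(0)=0$. We improve it by the standard iteration (cf. \cite{BG, Dal}). Suppose that for some $k\geq2$
\begin{equation}\label{normal}
d\varphi(0)=0,\qquad\varphi(z,0)=p(z)+O(|z|^{k+1}),
\end{equation}
where $p$ is a homogeneous polynomial of degree $k$, possibly zero. This is true at the outset with $k=2$.

If $p$ is not pluriharmonic, we stop. Otherwise $p=\Re h$ for a homogeneous holomorphic polynomial $h$, and we replace $w$ by $w-h(z)$. The new graphing function is
\[
\varphi(z,t+\Im h(z))-\Re h(z).
\]
Since $\varphi_t=O(|z|+|t|)$, it satisfies \eqref{normal} with $k+1$ in place of $k$ and a new $p$. The functions $z$ are the same in all these charts.

By \eqref{forms} and \eqref{normal}, at each stage
\begin{equation}\label{leading}
a_{(z,0)}=d^cp+O(|z|^k),\qquad\omega_{(z,0)}=dd^cp+O(|z|^{k-1}).
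\end{equation}

\emph{Case 1: the iteration stops at step $k$.} We first check that $\tau(P)=k$. The hyperplane $\{w=0\}$ has order of contact $k$. A hypersurface with higher contact would be a graph $w=h(z)$, with $h$ holomorphic, $h=O(|z|^2)$, and
\[
\Re h(z)-\varphi(z,\Im h(z))=O(|z|^{k+1}).
\]
Comparing terms of lowest order shows that $h=O(|z|^k)$, and then that $p$ is the real part of the term of degree $k$ of $h$. This is impossible, since $p$ is not pluriharmonic.

Rescaling by $(z,w)\mapsto(\delta^{-1}z,\delta^{-k}w)$ and letting $\delta\to0$ turns the domain into the model $\{\Re w>p(z)\}$. For the Levi forms, \eqref{leading} gives
\[
\delta^{2-k}\,\omega_{(\delta z,0)}\longrightarrow(dd^cp)_z .
\]
The projection $H_P\to\C^m$ is an isometry, so by Proposition \ref{levi}(iii) inequality \eqref{frame} holds near $P$ for every $\kappa>\kappa(P)$. Hence $dd^cp$ is nonnegative and satisfies \eqref{frame} on all of $\C^m$ with $\kappa=\kappa(P)$. Averaging, we get
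\[
\langle dd^cp\rangle_1\leq\kappa(P)\langle dd^cp\rangle_2.
\]
On the other hand, $\langle dd^cp\rangle_1$ is a multiple of $r^{k-2}$, so Proposition \ref{average} gives
\[
\langle dd^cp\rangle_2=\frac2k\langle dd^cp\rangle_1.
\]
These means are positive, because $dd^cp$ is nonnegative and not identically zero. Therefore $k\leq2\kappa(P)$.

\emph{Case 2: the iteration never stops.} Apply Lemma \ref{structure} with $V=\{P\}$ in each of the charts. The surface $S$ is the union of the curves that start at $P$, are tangent to $H$, and project onto rays of the $z$-space. Its germ is therefore the same in all charts, and $\Lambda$ changes only by a positive continuous factor.

In the chart of step $k$, \eqref{leading} gives
\[
|a_{(z,t)}|\lesssim|z|^{k-1}+|t|,\qquad|\omega_{(z,t)}|\lesssim|z|^{k-2}+|t|.
\]
The first bound, \eqref{ode} and Gronwall's inequality give $\psi(z)=O(|z|^k)$. The second then gives $\Lambda(z)=O(|z|^{k-2})$. Since $k$ is arbitrary, Lemma \ref{doubling}, applied in the first chart, shows that $S$ is a complex hypersurface.
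\end{proof}

\section{Subelliptic estimates at points of finite type}\label{sub-sec}

We need three classical results.

\begin{thm}\label{classical}
Let $\Omega$ be a smooth bounded pseudoconvex domain and $P\in b\Omega$.
\begin{enumerate}
\item[(i)] \emph{(Bloom--Graham \cite{BG})} If $\tau(P)<\infty$, the real and imaginary parts of $L_1,\dots,L_m$ and their commutators of length at most $\tau(P)$ span $T_P(b\Omega)$.
\item[(ii)] \emph{(Rothschild--Stein \cite{RS})} Suppose that smooth real vector fields $X_j$ and their commutators of length at most $\tau$ span the tangent space at a point. Then $\|f\|_{1/\tau}\lesssim\sum_j\|X_jf\|+\|f\|$ for smooth $f$ supported near that point.
\item[(iii)] \emph{(Catlin \cite{Cat})} Suppose that a subelliptic estimate of order $\eps$ holds on $(0,q)$-forms near $P$, and that $|\rho(\zeta)|\lesssim|\zeta-P|^\gamma$ on a germ of a $q$-dimensional variety through $P$. Then $\eps\leq1/\gamma$.
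\end{enumerate}
\end{thm}

The next statement is well known (cf. \cite{Der}). We include the short proof.

\begin{prop}\label{sub}
If \eqref{max} holds near $P$ and $\tau(P)<\infty$, then a subelliptic estimate of order $\eps=1/\tau(P)$ holds on $(0,q)$-forms near $P$.
\end{prop}

\begin{proof}
Use real coordinates $(\xi,\rho)\in\R^{2n-1}\times\R$ near $P$, and write $\tn{\cdot}_s$ for Sobolev norms in the tangential variables $\xi$. Let $X_1,\dots,X_{2m}$ be the real and imaginary parts of $L_1,\dots,L_m$. Write $X_j=X_j^0+\rho Y_j$, where $X_j^0$ is tangential and has coefficients independent of $\rho$.

The form $\rho u$ vanishes on $b\Omega$, so $\|\rho u\|_1^2\lesssim Q(\rho u)\lesssim Q(u)$. With \eqref{max}, this gives $\sum_j\|X_j^0u\|^2\lesssim Q(u)$. Apply parts (i) and (ii) of Theorem \ref{classical} to the fields $X_j^0$ on each level set of $\rho$, and integrate in $\rho$. We obtain $\tn{u}_\eps^2\lesssim Q(u)$.

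The field $\partial_\rho$ is a combination, with smooth complex coefficients, of $\overline L_n$ and tangential fields. Hence
\[
\tn{\partial_\rho u}_{\eps-1}\lesssim\|\overline L_nu\|+\tn{u}_\eps.
\]
Finally, even reflection and the Fourier transform give $\|u\|_\eps\lesssim\tn{u}_\eps+\tn{\partial_\rho u}_{\eps-1}$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{rough}}\label{proof-sec}

\begin{proof}[Proof of Theorem \ref{main}]
By \cite{Der, BM}, maximal estimates imply \eqref{Dq}. Since $q\leq m-1$, the pinching constant is finite at every boundary point. By Proposition \ref{noleaf}, $b\Omega$ contains no complex hypersurface. Lemma \ref{type} then gives (i).

Proposition \ref{sub} yields a subelliptic estimate of order $1/\tau(P)$, and hence of every smaller order. By Theorem \ref{classical}(iii) this implies (iii). A hypersurface with order of contact $\tau(P)$ contains a $q$-dimensional complex manifold through $P$. So Theorem \ref{classical}(iii) also excludes $\eps>1/\tau(P)$, which proves (ii).

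A partition of unity now gives a global subelliptic estimate. Thus $N_q$ is compact, and it is bounded on each $W^s$ by the theorem of Kohn and Nirenberg \cite[Theorem 4.6]{Str}. For $q=1$, (iii) says that the D'Angelo type at $P$ equals $\tau(P)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rough}]
Let $V\subseteq M$ be a complex manifold of dimension $q$, and let $P\in V$. By Lemmas \ref{structure} and \ref{slide}, the surface $S$ is a complex hypersurface near $P$, and it contains the germ of $V$. This proves (i).

A variety of dimension at least $q$ contains a complex manifold of dimension $q$. By (i), the presence of such a variety in $M$ would produce a complex hypersurface in $M$. Since \eqref{Dq} makes $\kappa$ finite everywhere, Proposition \ref{noleaf} excludes this when $M$ bounds a bounded domain.
\end{proof}

\appendix

\section{Unitary averages}\label{average-app}

Let $m\geq2$, and let $\eta$ be a continuous $2$-form on a ball centered at $0\in\C^m$. With $dg$ the Haar probability measure on $U(m)$, define
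\[
\langle\eta\rangle_j(r)=\int_{U(m)}\eta_{rge_1}(ge_j,ige_j)\,dg\qquad(j=1,\dots,m).
\]
By invariance of $dg$, the means with $j\geq2$ all coincide. So the mean of $\tr\eta$ over $\{|z|=r\}$ is $\langle\eta\rangle_1+(m-1)\langle\eta\rangle_2$. The following identity is a variant of the Lelong--Jensen formula.

\begin{prop}\label{average}
For every $1$-form $\sigma$ of class $C^1$,
\[
\langle d\sigma\rangle_2(r)=\frac2{r^2}\int_0^rs\,\langle d\sigma\rangle_1(s)\,ds.
\]
\end{prop}

\begin{proof}
Replacing $\sigma$ by $\int g^*\sigma\,dg$ changes neither side, so we may assume that $\sigma$ is invariant under $U(m)$. Invariance under $\mathrm{diag}(1,-1,\dots,-1)$ shows that $\sigma_{re_1}$ vanishes on the complex span of $e_2,\dots,e_m$. Hence, away from the origin,
\[
\sigma=f(r)\,dr+\frac{b(r)}{r^2}\,\alpha,\qquad\alpha=\sum_j(x_j\,dy_j-y_j\,dx_j),
\]
where $r=|z|$, $z_j=x_j+iy_j$, and $b(r)=\sigma_{re_1}(ire_1)$. In particular $b(0)=0$. We compute
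\[
d\sigma=(br^{-2})'\,dr\wedge\alpha+2br^{-2}\sum_jdx_j\wedge dy_j.
\]
Evaluating at $re_1$ gives $\langle d\sigma\rangle_1=b'/r$ and $\langle d\sigma\rangle_2=2b/r^2$, and the identity follows.
\end{proof}

\section{The Levi form of a graph}\label{levi-app}

\begin{prop}\label{levi}
In a graph chart centered at $P$, let $a$, $\beta$ and $\omega$ be as in \eqref{forms}, and let $\pi:H\to\C^m$ be the projection on the $z$-variables.
\begin{enumerate}
\item[(i)] We have $H=\ker(a-dt)$, and $\pi$ is a complex linear isomorphism on each fiber. The form $\omega$ is of type $(1,1)$, and $v\mapsto\omega(\pi v,i\pi v)$ is a positive multiple of the Levi form on $H$.
\item[(ii)] If \eqref{Dq} holds near $P$, then $\tr\omega\lesssim\sum_{j\leq q}\omega(e_j,ie_j)$ near the origin.
\item[(iii)] If $\kappa(P)<\infty$, then \eqref{frame} holds near the origin for some $\kappa$. If moreover $\pi$ is an isometry at $P$ for the Euclidean metric of $\C^n$, one may take any $\kappa>\kappa(P)$.
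\end{enumerate}
\end{prop}

\begin{proof}
Take $\rho=\varphi(z,\Im w)-\Re w$, so that $\partial\rho=\partial_z\varphi-\frac12(1+i\varphi_t)\,dw$. The coefficient of $dw$ does not vanish, so $\pi$ is a complex linear isomorphism. On $M$ we have $w=\varphi+it$, and therefore
\[
d^c\rho|_M=d_z^c\varphi-\varphi_t\,d_z\varphi-(1+\varphi_t^2)\,dt=(1+\varphi_t^2)(a-dt).
\]
Hence $\theta=a-dt$ has kernel $H$, and $d\theta=(1+\varphi_t^2)^{-1}dd^c\rho$ on $H$. Also
\[
d\theta=d_za+dt\wedge\beta=\omega-\theta\wedge\beta,
\]
so $d\theta=\pi^*\omega$ on $H$. This proves (i).

Let $\mu_1\leq\dots\leq\mu_m$ be the eigenvalues of $v\mapsto\omega(v,iv)$ with respect to the standard metric of $\C^m$. By (i) and the min-max principle, up to a common positive factor, each $\mu_j$ lies between fixed positive multiples of $\lambda_j$. If $\pi$ is an isometry at $P$, these multiples can be taken arbitrarily close to $1$ by shrinking the neighborhood. So \eqref{Dq} and \eqref{pinch} carry over to the $\mu_j$, with the constants claimed.

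It remains to note that for every unitary basis $f_1,\dots,f_m$ we have $\omega(f_1,if_1)\leq\mu_m$, and that any $k$ of the numbers $\omega(f_j,if_j)$ have sum at least $\mu_1+\dots+\mu_k$.
\end{proof}

\end{document}
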